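\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{thm}{Theorem}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\def\mcE{\mathcal{E}}
\def\mcF{\mathcal{F}}
\def\msG{\mathscr{G}}
\def\USC{\mathcal{USC}}
\def\eps{\varepsilon}
\numberwithin{equation}{section}

\begin{document}
\title[Non-attainment of the conformal walk dimension]{Non-attainment of the conformal walk dimension on Sierpinski carpets and Menger sponges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the conformal walk dimension of Brownian motion on the Menger sponge is not attained: no time change of the process has Gaussian heat kernel estimates in a metric quasisymmetric to the Euclidean one. The same holds on every unconstrained Sierpinski carpet, and in particular on the standard carpet, which answers a question of Kajino and Murugan.
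\end{abstract}

\maketitle

\section{Introduction}
In \cite{CQ2}, Cao and Qiu proved that an unconstrained Sierpinski carpet ($\USC$) carries only one symmetric self-similar resistance form, up to a constant. Their argument, which follows Barlow, Bass, Kumagai and Teplyaev \cite{BBKT}, has two steps. A priori estimates show that any two candidates are comparable. One then subtracts an almost optimal multiple of one candidate from the other, and applies the same estimates to the difference. Here we solve a different problem, and one step of our proof is a similar argument for harmonic functions near a face of a cell.

Brownian motion on a fractal typically has sub-Gaussian heat kernel estimates, with walk dimension $d_W>2$. Kigami \cite{Kig} proved that on the two-dimensional Sierpinski gasket these estimates become Gaussian after a suitable time change and change of metric. Kajino and Murugan \cite{KM2} defined the \emph{conformal walk dimension} as the infimum of the walk dimensions obtainable by a time change and a quasisymmetric change of metric. They proved that it equals $2$ whenever it is finite, and that the infimum is not attained on the Vicsek set or on the gaskets of dimension at least three. For generalized Sierpinski carpets, they showed that attainment would imply attainment by the energy measure of a harmonic function. Whether the standard carpet attains the infimum was left as an open problem \cite[Section 7]{KM2}. To our knowledge, the answer has not been known for any generalized Sierpinski carpet.

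On these fractals the harmonic functions form an infinite dimensional space and the renormalization factor is unknown, so the explicit computations available on gaskets have no counterpart. Our first theorem settles the problem in the plane.

\begin{thm}\label{thm1}
Let $K$ be a $\USC$, for example the standard Sierpinski carpet or any planar generalized Sierpinski carpet. Then the conformal walk dimension of Brownian motion on $K$ is not attained.
\end{thm}

The main steps of the proof use neither planarity nor the positivity of the capacity of points. This allows us to treat also the Menger sponges $M_{d,k}\subset\mathbb{R}^d$ with contraction ratio $1/k$ (see Definition \ref{def21}). The classical Menger sponge is $M_{3,3}$.

\begin{thm}\label{thm2}
Let $d,k\geq 3$, and assume that $d=3$ or $k\geq 4$. Then the conformal walk dimension of Brownian motion on $M_{d,k}$ is not attained.
\end{thm}

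We do not decide the problem for the other generalized Sierpinski carpets in dimension $d\geq3$. The analogous question for the Ahlfors regular conformal dimension (see \cite{MS}) is not considered here.

The paper is organized as follows.

Sections \ref{sec2} and \ref{sec3} are preliminary. In Section \ref{sec2} we define the fractals and record their geometric properties. In Section \ref{sec3} we recall the Dirichlet forms, and the facts about the conformal walk dimension that we need.

Next, Sections \ref{sec4} and \ref{sec5} contain two opposing estimates. In Section \ref{sec4}, by comparison and subtraction, we show that a harmonic function is very flat near a point where its restriction to a face of $K$ has a minimum. In Section \ref{sec5}, we show that attainment produces a harmonic function which is not flat on any face of any small cell.

Lastly, in Section \ref{sec6}, we deduce that a level set of this function never touches a face of a cell from one side. The holes of the fractal force such a touching point to exist, and both theorems follow.

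\section{The geometry of carpets and sponges}\label{sec2}
In this section, we fix the geometric notation. Let $\square=[0,1]^d$, and let $\msG$ be its group of isometries. We write $x=(x_1,\dots,x_d)$ and call the last coordinate direction \emph{vertical}.

\begin{definition}\label{def21}
Let $k\geq3$, let $\Psi_i(x)=x/k+c_i$, $1\leq i\leq N$, map $\square$ into itself, and let $K=\bigcup_{i=1}^N\Psi_iK$ be the associated self-similar set.

(a). $K$ is an \emph{unconstrained Sierpinski carpet} \cite{CQ1} if $d=2$, $N<k^2$, the squares $\Psi_i\square$ have disjoint interiors, and their union is connected, is $\msG$-invariant and contains $\partial\square$.

(b). $K$ is the \emph{Menger sponge} $M_{d,k}$ if $d\geq3$ and the $\Psi_i\square$ are the cubes $\prod_{j=1}^d[\frac{i_j}{k},\frac{i_j+1}{k}]$ for which at most one of the \emph{digits} $i_1,\dots,i_d$ is different from $0$ and $k-1$.
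\end{definition}

\noindent\textbf{Basic settings and notations.}\vspace{0.2cm}

(a). From now on, $K$ is one of the sets in Theorems \ref{thm1} and \ref{thm2}. The letters $c,C$ denote positive constants which may change from line to line.

(b). Let $W_n=\{1,\dots,N\}^n$. For $w\in W_n$, put $|w|=n$ and $\Psi_w=\Psi_{w_1}\circ\cdots\circ\Psi_{w_n}$. We call $\square_w=\Psi_w\square$ an \emph{$n$-cube} and $K_w=\Psi_wK$ an \emph{$n$-cell}. A \emph{face} of $K_w$ is its intersection with a $(d-1)$-dimensional face of $\square_w$.

(c). We put $B(x,r)=\{y\in K:|x-y|<r\}$ and
\[
F=K\cap\{x_d=0\},\qquad F'=K\cap\{x_d=1\},\qquad K^\circ=K\cap(0,1)^d.
\]

(d). The \emph{folding map} $\pi:\mathbb{R}^d\to\square$ is given by $\pi(x)_j=\dist(x_j,2\mathbb{Z})$. For $z\in\mathbb{Z}^d$, it maps $z+K$ isometrically onto $K$.\vspace{0.2cm}

We will use the following elementary properties.\vspace{0.2cm}

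(A1). \emph{$K$ contains the edges of $\square$. Each element of $\msG$ preserves $K$ and permutes the $n$-cells.}

(A2). \emph{The $n$-cubes have disjoint interiors. In particular, $K$ coincides with $K_w$ in the interior of $\square_w$, and an $n$-cell contains a ball of radius $k^{-n-1}$.}

(A3). \emph{An $n$-cube which meets $\{x_d<k^{-n}\}$ is a cube of the grid $k^{-n}\mathbb{Z}^d$ with a face in $\{x_d=0\}$. Two such cubes at distance less than $k^{-n}$ share a vertical edge.}\vspace{0.2cm}

We call the cubes in (A3), and their cells, \emph{bottom} cubes and cells.

\begin{lemma}\label{lemma22}
$K$ is connected and locally path connected, and $K\setminus F$ is connected.
\end{lemma}
\begin{proof}
Let $S_n$ be the union of the edges of all $n$-cubes. These sets increase, and their union is dense in $K$. If two $1$-cubes intersect, then $\Psi_iS_0$ and $\Psi_jS_0$ have a common point, where $i,j$ are their indices. By (A3), this point can be chosen outside $F$. Since $S_{n+1}=\bigcup_i\Psi_iS_n$, induction shows that $S_n$ and $S_n\setminus F$ are connected. Hence $K$ and $K\setminus F$ are connected. All cells are then connected, so $K$ is a locally connected continuum, and therefore locally path connected.
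\end{proof}

\section{Review of Dirichlet forms and the conformal walk dimension}\label{sec3}
In this section, we collect known results. Let $\mu$ be the normalized Hausdorff measure on $K$. Brownian motion on $K$ corresponds to a strongly local regular Dirichlet form $(\mcE,\mcF)$ on $L^2(K,\mu)$ with the following two properties. See \cite{CQ1} and \cite[Section 6]{CQ2} for $\USC$'s, and \cite{BB,BBKT,Hino,Kaj} for sponges.\vspace{0.2cm}

(E1). \emph{The form is $\msG$-invariant. A function $f\in C(K)$ belongs to $\mcF$ if and only if every $f\circ\Psi_i$ does, and then $\mcE(f)=\rho\sum_i\mcE(f\circ\Psi_i)$, where $\rho>0$ is a constant.}

(E2). \emph{The heat kernel has two-sided sub-Gaussian estimates in the Euclidean metric, with $d_W=\frac{\log N}{\log k}+\zeta$, where $k^\zeta=\rho$.}\vspace{0.2cm}

Let $\Gamma(f)$ be the energy measure of $f$, normalized to have total mass $\mcE(f)$. By (E1),
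\begin{equation}\label{eqn31}
\Gamma(f)=\rho^n\sum_{w\in W_n}(\Psi_w)_*\Gamma(f\circ\Psi_w).
\end{equation}

\noindent\textbf{Harmonic functions.} Let $\Omega\subset K$ be open. A function $h$ which is locally in $\mcF$ on $\Omega$ is \emph{harmonic} if $\mcE(h,\psi)=0$ for all $\psi\in\mcF\cap C_c(\Omega)$. It is \emph{subharmonic} if $\mcE(h,\psi)\leq0$ for all such $\psi\geq0$. The set $\Omega$ may contain points of $F$, and harmonicity there is a Neumann condition.

We list some standard consequences of (E2); see \cite{GHL}. The Poincar\'e inequality holds. For each ball $B(x,r)$ there is a \emph{cutoff function} $\psi\in\mcF\cap C_c(B(x,2r))$ with
\begin{equation}\label{eqn32}
0\leq\psi\leq1,\qquad \psi=1\hbox{ on }B(x,r),\qquad \mcE(\psi)\leq Cr^{-\zeta}.
\end{equation}
Harmonic functions are continuous and obey the maximum principle. There are $A\geq2$ and $\alpha_0>0$ such that, if $h$ is harmonic in $B(x,Ar)$, then
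\begin{align}
\sup_{B(x,r)}h&\leq C\inf_{B(x,r)}h\quad\hbox{ provided }h\geq0,\label{eqn33}\\
|h(x)-h(y)|&\leq C\big(|x-y|/r\big)^{\alpha_0}\sup_{B(x,Ar)}|h|\quad\hbox{ for }y\in B(x,r),\label{eqn34}\\
\big(\osc_{B(x,r)}h\big)^2&\leq Cr^\zeta\,\Gamma(h)\big(B(x,Ar)\big).\label{eqn35}
\end{align}
The last inequality combines the Poincar\'e and mean value inequalities.

Let $\psi\in\mcF\cap C_c(\Omega)$. If $u$ is locally bounded in $\Omega$, and is either harmonic or nonnegative and subharmonic, then testing with $\psi^2u$ gives
\begin{equation}\label{eqn36}
\int\psi^2\,d\Gamma(u)\leq4\int u^2\,d\Gamma(\psi).
\end{equation}
If $0\leq u\leq1$ is subharmonic and $\eps>0$, then testing with $\psi^2/(1+\eps-u)$ gives
\begin{equation}\label{eqn37}
\int\psi^2\,d\Gamma\big(\log(1+\eps-u)\big)\leq4\mcE(\psi).
\end{equation}
A continuous function $u\geq0$ which is harmonic on $\{u>0\}$ is subharmonic. Indeed, this is clear for $(u-\eps)^+$, and \eqref{eqn36} allows us to let $\eps\to0$.\vspace{0.2cm}

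\noindent\textbf{The conformal walk dimension.} For a metric $\theta$ on $K$, write $\theta(E)$ for the $\theta$-diameter of $E$. The notation $\diam$ is reserved for the Euclidean diameter. If $\theta$ is quasisymmetric to the Euclidean metric, then by \cite[Chapters 10 and 11]{Hei} there is $\beta\in(0,1]$ such that
\begin{equation}\label{eqn38}
c\Big(\frac{\diam E}{\diam E'}\Big)^{1/\beta}\leq\frac{\theta(E)}{\theta(E')}\leq C\Big(\frac{\diam E}{\diam E'}\Big)^{\beta}
\end{equation}
whenever $E\subset E'\subset K$ and $\diam E>0$.

\begin{definition}[\cite{KM2}]\label{def31}
The conformal walk dimension is \emph{attained} if there are a metric $\theta$ quasisymmetric to the Euclidean metric, and a smooth Radon measure $\nu$ of full quasi-support, such that the time change of $(\mcE,\mcF)$ by $\nu$ satisfies on $(K,\theta)$ the parabolic Harnack inequality with walk dimension $2$.
\end{definition}

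This Harnack inequality is equivalent to volume doubling together with Gaussian heat kernel estimates. We only need the following consequences of it.

\begin{proposition}[\cite{KM1,KM2}]\label{prop32}
Let $\theta,\nu$ be as in Definition \ref{def31}. Then $\Gamma(f)\ll\nu$ for every $f\in\mcF\cap C(K)$, and
\begin{equation}\label{eqn39}
\nu\big(B(x,r)\big)\asymp r^{-\zeta}\,\theta\big(B(x,r)\big)^2\quad\hbox{ for }x\in K,\ 0<r\leq1.
\end{equation}
\end{proposition}

\noindent\textbf{Remark.} Both assertions come from general theory, so they apply to $\USC$'s as well as to sponges. The first is the absolute continuity of energy measures under Gaussian estimates \cite{KM1}. For the second, Gaussian estimates imply that the capacity of a $\theta$-annulus of radius $s$ is comparable to $s^{-2}$ times the $\nu$-measure of its inner ball. Capacity is unaffected by time change. For $s=\theta(B(x,r))$, it is therefore comparable to $r^{-\zeta}$, by (E2) and quasisymmetry. See also \cite{BM1}.

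\section{A boundary comparison theorem}\label{sec4}
In this section, we study harmonic functions near the face $F$. Attainment is not assumed.\vspace{0.2cm}

\noindent\textbf{Basic setting in Section \ref{sec4}.} Let $\phi$ be the function of least energy among those in $\mcF$ which equal $0$ on $F$ and $1$ on $F'$, quasi-everywhere. It satisfies $0\leq\phi\leq1$ and is harmonic off $F\cup F'$. We will see in Subsection \ref{sec41} that it is continuous. We fix $y\in F$ and put
\[
\Phi(r)=\sup_{B(y,r)}\phi.
\]

\begin{theorem}\label{thm41}
(a). Let $u\geq0$ be continuous near $y$ and harmonic off $F$. If $u$ does not vanish identically in any neighborhood of $y$, then $u\geq s\phi$ near $y$ for some $s>0$.

(b). Let $f$ be harmonic in a neighborhood of $y$ in $K$, with $f\geq0$ on $F$ and $f(y)=0$. Then
\[
\sup_{B(y,r)}|f|=o\big(\Phi(Ar)\big)\quad\hbox{ as }r\to0.
\]
\end{theorem}

In a Euclidean half-space, (a) is Hopf's lemma, and (b) says that $\nabla f(y)=0$. On $K$ there is no pointwise gradient, and we do not know the rate of decay of $\Phi$. We obtain (b) by subtraction instead.

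\subsection{Decay at a face}\label{sec41}
We first observe that
\begin{equation}\label{eqn41}
\int g^2\,d\mu\leq C\mcE(g)\quad\hbox{ for every }g\in\mcF\cap C(K)\hbox{ with }g|_F=0.
\end{equation}
Indeed, let $\tilde g(x)=g(\pi(kx-e_d))$ on the bottom $1$-cells, where $e_d$ is the vertical unit vector, and let $\tilde g=0$ on the other $1$-cells. Then $\tilde g$ is continuous, and $\mcE(\tilde g)\leq C\mcE(g)$ by (E1). Since $\tilde g$ vanishes on a $1$-cell, \eqref{eqn41} follows from the Poincar\'e inequality.

\begin{lemma}\label{lemma42}
There are $C,\alpha>0$ with the following property. Let $r\leq1$, and let $f\leq1$ be continuous on $B(x,r)$, harmonic off $F$, and nonpositive on $F$. Then $f(x)\leq C(x_d/r)^\alpha$.
\end{lemma}
\begin{proof}
We may assume $x_d>0$. Let $L_0=5k\sqrt d$. We first show that $f(x)\leq1-c$ if $r\geq L_0x_d$.

Choose $n$ with $k^{-n-1}\leq x_d<k^{-n}$, and an $n$-cell $K_w$ containing $x$. It is a bottom cell. The function $f^+$ is subharmonic, and
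\[
g=\log\frac{1+\eps}{1+\eps-f^+}\geq0
\]
vanishes on $F$. By \eqref{eqn32} and \eqref{eqn37}, $\Gamma(g)(K_w)\leq C\rho^n$. So \eqref{eqn31} and \eqref{eqn41} give $\int g\circ\Psi_w\,d\mu\leq C$. On the other hand, \eqref{eqn33} gives $1-f^+\leq1-f\leq C(1-f(x))$ on $B(x,x_d/A)$, and this ball contains a fixed proportion of $K_w$. Hence
\[
-\log\big(\eps+C(1-f(x))\big)\leq C,
\]
and the claim follows as $\eps\to0$.

Now put $R_j=(2L_0+1)^jx_d$ and $m_j=\sup_{B(x,R_j)}f^+$. For $z\in B(x,R_j)$ we have $B(z,L_0z_d)\subset B(x,R_{j+1})$. Thus $m_j\leq(1-c)m_{j+1}$ as long as $R_{j+1}\leq r$, and the lemma follows by iteration.
\end{proof}

\noindent\textbf{Remark.} An element of $\mcF$ which vanishes quasi-everywhere on $F$ is a limit in $\mcF$ of functions in $\mcF\cap C_c(K\setminus F)$ \cite[Theorem 4.4.3]{FOT}. So the proof only needs $f^+$ to be subharmonic and to vanish quasi-everywhere on $F$. It therefore applies to $\phi$ near $F$, and gives $\phi(x)\leq Cx_d^\alpha$. By symmetry, $\phi\in C(K)$. By \eqref{eqn33} and Lemma \ref{lemma22}, we have $\phi>0$ off $F$ and $\phi<1$ off $F'$.

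\subsection{A comparison lemma}
The next lemma is the a priori estimate of our argument. It is a one-sided boundary Harnack inequality. The proof is a version of the box argument of Bass and Burdzy \cite{BaBu}; see also \cite{Aik,BM2,DS}.

\begin{lemma}\label{lemma43}
There is $L\geq4A$, and for each $\delta>0$ there is $C_\delta>0$, with the following property. Let $r\leq1/L$, and let $f,v$ be continuous on $B(y,Lr)$ and harmonic off $F$. Assume that $f\leq1$, that $f\leq0$ on $F$, and that $v\geq0$. Then, for every $a\in B(y,r)$ with $a_d\geq\delta r$,
\[
v(a)f\leq C_\delta\,v\quad\hbox{ on }B(y,r).
\]
\end{lemma}
\begin{proof}
We may assume $v(a)=1$.\vspace{0.2cm}

\textit{Step 1. There is $\gamma>0$, depending only on $K$, such that}
\begin{equation}\label{eqn42}
v(x)\geq c_\delta(x_d/r)^\gamma\quad\hbox{ for every }x\in B(y,2r).
\end{equation}

By Lemma \ref{lemma22}, there is a compact connected set $E\subset K\setminus F$ containing $K\cap\{x_d\geq1/k\}$. Let $K_w$ be a bottom $n$-cell. Then $\Psi_wE$ is connected, has diameter at most $\sqrt d\,k^{-n}$, and lies at height at least $ck^{-n}$. Cover it by a bounded number of small balls and apply \eqref{eqn33}. We find that the values of $v$ on $\Psi_wE$ are comparable with a uniform constant, provided $B(y,Lr)$ contains the $k^{-n}$-neighborhood of $K_w$.

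Choose $m$ with $k^{-m-1}\leq4r<k^{-m}$. A point $x\in B(y,2r)\setminus F$ lies in $\Psi_wE$ for a bottom $n$-cell $K_w$, where $k^{-n-1}\leq x_d<k^{-n}$ and $n\geq m$. The set $\Psi_wE$ meets the corresponding set of the parent of $K_w$. So we can pass to the ancestor of level $m$ in $n-m$ steps. We do the same for $a$. By (A3), the two ancestors share a vertical edge, and so their copies of $E$ intersect. For $L$ large, the proviso above holds along the whole chain. This proves \eqref{eqn42}.\vspace{0.2cm}

\textit{Step 2. Let $\lambda=2^{-\gamma-1}$, $r_j=(1+2^{-j})r$ and $M_j=(1-2^{-j})M$. If $M=M(\delta)$ is large, then}
\begin{equation}\label{eqn43}
f-M_jv\leq\lambda^j\quad\hbox{ on }B(y,r_j),\hbox{ for every }j\geq0.
\end{equation}

This is clear for $j=0$. Assume it for $j$, and let $x\in B(y,r_{j+1})$ satisfy $f(x)>M_{j+1}v(x)$. Then $2^{-j-1}Mv(x)<\lambda^j$, so \eqref{eqn42} gives
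\[
x_d\leq\big(2/(c_\delta M)\big)^{1/\gamma}\,2^{-j}r.
\]
Apply Lemma \ref{lemma42} to $\lambda^{-j}(f-M_jv)$ on $B(x,2^{-j-1}r)\subset B(y,r_j)$. We get
\[
f(x)-M_{j+1}v(x)\leq f(x)-M_jv(x)\leq C\lambda^j(c_\delta M)^{-\alpha/\gamma}\leq\lambda^{j+1},
\]
if $M$ is large, independently of $j$. This proves \eqref{eqn43}, and letting $j\to\infty$ gives $f\leq Mv$ on $B(y,r)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm41}}
The proof of (b) resembles the scheme of \cite[Section 6]{CQ2} and \cite{BBKT}. Lemma \ref{lemma43} shows that a best comparison constant exists, and the same lemma, applied to the difference, improves it. For harmonic functions in Euclidean domains, this use of a best constant is familiar from Caffarelli's lemma on linear behavior at regular boundary points \cite[Chapter 11]{CS}.

\begin{proof}[Proof of Theorem \ref{thm41}]
(a). For small $r$, choose $a\in B(y,r)\setminus F$ with $u(a)>0$, and apply Lemma \ref{lemma43} to the pair $\phi,u$.

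(b). For small $r$, define
\[
t(r)=\min\{t\geq0:\ f+t\phi\geq0\hbox{ on }B(y,r)\}.
\]
This number is finite by Lemma \ref{lemma43}, applied to the pair $-f,\phi$. It is nondecreasing in $r$; let $t_0=\lim_{r\to0}t(r)$. The function $f+t(Ar)\Phi(Ar)$ is nonnegative and harmonic in $B(y,Ar)$. Since $f(y)=0$, \eqref{eqn33} gives
\begin{equation}\label{eqn44}
\sup_{B(y,r)}|f|\leq C\,t(Ar)\,\Phi(Ar).
\end{equation}
So it suffices to prove $t_0=0$. Suppose that $t_0>0$.

By \eqref{eqn42}, $\Phi(r)\geq cr^\gamma$. Hence there are arbitrarily small $r$ such that
\begin{equation}\label{eqn45}
\Phi(2ALr)\leq2(2AL)^\gamma\,\Phi(r).
\end{equation}
We consider only such $r$. The constants below may depend on $f$ and $t_0$, but not on $r$. We claim that there is $a\in B(y,2Ar)$ with
\begin{equation}\label{eqn46}
a_d\geq cr,\qquad f(a)+t_0\phi(a)\geq c\,\Phi(r).
\end{equation}
To see this, choose $x\in B(y,r)$ with $\phi(x)\geq\Phi(r)/2$.\vspace{0.2cm}

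\textit{Case 1. $f(x)\geq-t_0\Phi(r)/4$.} By Lemma \ref{lemma42} and \eqref{eqn45}, we have $x_d\geq cr$. So we can take $a=x$.\vspace{0.2cm}

\textit{Case 2. $f(x)<-t_0\Phi(r)/4$.} Let $M=\sup_{B(y,Ar)}f\geq0$. Applying \eqref{eqn33} to $M-f$, we get $M-f(x)\leq CM$. So $f(x')\geq c\Phi(r)$ for some $x'\in B(y,Ar)$. By \eqref{eqn44} and \eqref{eqn45}, $|f|\leq C\Phi(r)$ on $B(y,2Ar)$. By \eqref{eqn34}, it follows that $f\geq c\Phi(r)$ on a cell which contains $x'$, lies in $B(y,2Ar)$, and has diameter at least $cr$. We take $a$ on the top face of this cell.\vspace{0.2cm}

This proves the claim. Now put $R=2Ar$ and $v=f+t(LR)\phi$. The function $v$ is nonnegative on $B(y,LR)$ and harmonic off $F$. By \eqref{eqn45} and \eqref{eqn46}, $v(a)\geq c\Phi(LR)$. Lemma \ref{lemma43}, applied to the pair $\phi/\Phi(LR),v$, gives $v\geq c_1\phi$ on $B(y,R)$, with $c_1>0$ independent of $r$. Therefore
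\[
t(R)\leq\big(t(LR)-c_1\big)^+.
\]
Letting $r\to0$, we obtain $t_0\leq(t_0-c_1)^+$, a contradiction.
\end{proof}

\section{An estimate of oscillations on faces}\label{sec5}
In this section, we derive from attainment a harmonic function which oscillates on every face.

\begin{definition}\label{def51}
A \emph{Gaussian pair} $(h,\theta)$ consists of a function $h$ harmonic in $K^\circ$ and a metric $\theta$ on $K$ satisfying \eqref{eqn38}, such that
\begin{equation}\label{eqn51}
\Gamma(h)\big(B(x,r)\big)\asymp r^{-\zeta}\,\theta\big(B(x,r)\big)^2\quad\hbox{ whenever }0<2r\leq\dist(x,\partial\square).
\end{equation}
\end{definition}

Call a ball or a cell \emph{inner} if its distance to $\partial\square$ is at least $100A$ times its diameter. Let $(h,\theta)$ be a Gaussian pair. By \eqref{eqn32}, \eqref{eqn35}, \eqref{eqn36}, \eqref{eqn38} and (A2), every inner ball $B$ and every inner $n$-cell $Q$ satisfy
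\begin{equation}\label{eqn52}
\osc_Bh\asymp\theta(B),\qquad\osc_Qh\asymp\theta(Q),\qquad\Gamma(h)(Q)\asymp\rho^n\theta(Q)^2.
\end{equation}
In particular, $h$ is not constant on any nonempty open set. The goal of the section is the following theorem.

\begin{theorem}\label{thm52}
(a). If the conformal walk dimension is attained, then a Gaussian pair exists.

(b). For each Gaussian pair $(h,\theta)$ there is $c>0$ such that
\[
\osc_{F_Q}h\geq c\,\theta(Q)\quad\hbox{ for every inner cell }Q\hbox{ and every face }F_Q\hbox{ of }Q.
\]
\end{theorem}

For generalized Sierpinski carpets, (a) is a weak form of the reduction in \cite[Section 6]{KM2}. We repeat the blow-up argument so that $\USC$'s are covered.

\begin{proof}[Proof of Theorem \ref{thm52} (a)]
Let $\theta,\nu$ be as in Definition \ref{def31}, and let $U=K\setminus(F\cup F')$. The function $\phi$ is not locally constant on $U$, since it passes from $0$ to $1$ along a vertical edge. So $\Gamma(\phi)(U)>0$ by \eqref{eqn35}. By Proposition \ref{prop32}, the density $g=d\Gamma(\phi)/d\nu$ exists, and it has a $\nu$-Lebesgue point $z\in U$ with $0<g(z)<\infty$. Choose $w(n)\in W_n$ with $z\in K_{w(n)}$, and put
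\[
s_n=\theta(K_{w(n)}),\qquad h_n=\frac{\phi\circ\Psi_{w(n)}-\phi(z)}{s_n},\qquad\theta_n(x,x')=\frac{\theta(\Psi_{w(n)}x,\Psi_{w(n)}x')}{s_n}.
\]
The metrics $\theta_n$ have diameter $1$ and satisfy \eqref{eqn38} with the same constants. So a subsequence converges uniformly to a metric $\theta_\infty$ satisfying \eqref{eqn38}.

For large $n$, the function $h_n$ is harmonic in $K^\circ$. Since $z$ is a Lebesgue point, \eqref{eqn35}, \eqref{eqn38} and \eqref{eqn39} show that the $h_n$ are uniformly bounded. By \eqref{eqn34}, a further subsequence converges locally uniformly in $K^\circ$ to a function $h$. By \eqref{eqn36}, applied to $h_n-h_m$, the convergence also holds locally in energy. Thus $h$ is harmonic.

Let $B=B(x,r)$ be as in \eqref{eqn51}. By \eqref{eqn31} and the choice of $z$,
\[
\Gamma(h_n)(B)=\frac{\Gamma(\phi)(\Psi_{w(n)}B)}{\rho^ns_n^2}=g(z)\frac{\nu(\Psi_{w(n)}B)}{\rho^ns_n^2}+o(1).
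\]
By (A2), $\Psi_{w(n)}B$ is a ball of radius $k^{-n}r$. So by \eqref{eqn39}, the main term is comparable to $r^{-\zeta}\theta_n(B)^2$, uniformly in $n$ and $B$. Passing to the limit, we see that $(h,\theta_\infty)$ is a Gaussian pair.
\end{proof}

For (b) we use the line segments contained in $F$. By a \emph{row} we mean the set of indices of the $k$ cubes of level one along an edge of $\square$ which lies in $F$ and is parallel to the first axis. There are $\ell=2^{d-2}$ rows, and they are disjoint.

\begin{lemma}\label{lemma53}
$\ell\rho>1$.
\end{lemma}
\begin{proof}
For a $\USC$, we have $\rho\geq k^2/N>1$ by \cite[Section 4.2]{CQ2}. For a sponge, we use the classical shorting bound (see \cite{BB}), together with an argument for strictness in the spirit of \cite{Kaj}.

Let $a_j$ be the number of $1$-cells with last digit $j$. Put $S=\sum_{j=0}^{k-1}a_j^{-1}$ and $t_j=(a_jS)^{-1}$. On a cell $K_i$ with last digit $j$, define
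\[
\tilde\phi\circ\Psi_i=t_0+\cdots+t_{j-1}+t_j\phi.
\]
Since $\phi$ is invariant under the symmetries preserving $F$, the function $\tilde\phi$ is well defined and continuous. It equals $0$ on $F$ and $1$ on $F'$, and
\[
\mcE(\tilde\phi)=\rho\sum_ja_jt_j^2\,\mcE(\phi)=\rho S^{-1}\mcE(\phi).
\]
Let $K_i$ be the cell with digits $(1,0,\dots,0)$. The cube above it has been removed, so $x=\Psi_i(\frac1k,\dots,\frac1k,1)$ lies in no other $1$-cell. Hence $\tilde\phi$ has a local maximum at $x$. It is not constant near $x$, because $\phi<1$ off $F'$. By \eqref{eqn33}, $\tilde\phi$ is not harmonic near $x$. Therefore $\mcE(\tilde\phi)>\mcE(\phi)$, that is, $\rho>S$.

Finally, $a_0=a_{k-1}=\ell\,(2+(d-1)(k-2))$, and $a_j=2\ell$ for the other $j$. So
\[
\ell S=\frac{2}{2+(d-1)(k-2)}+\frac{k-2}{2},
\]
which is at least $1$ if $d=3$ or $k\geq4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm52} (b)]
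By symmetry, we may assume $Q=K_w$ and $F_Q=\Psi_wF$, with $w\in W_n$. Suppose that $\osc_{F_Q}h\leq\eps\,\theta(Q)$ for some $\eps\in(0,1)$. We must bound $\eps$ from below.

Consider the words $v$ all of whose letters belong to rows. Let $\Sigma$ be the set of those for which $\theta(K_{wv})\leq\eps\,\theta(Q)$, while no proper prefix of $v$ satisfies this inequality. By \eqref{eqn38}, $\Sigma$ is finite, and
\begin{equation}\label{eqn53}
\theta(K_{wv})\asymp\eps\,\theta(Q)\hbox{ for }v\in\Sigma,\qquad m:=\min_{v\in\Sigma}|v|\geq c\log(1/\eps)-C.
\end{equation}

First, we use the triangle inequality for $\theta$. Choose rows $I_1,I_2,\dots$ independently and uniformly at random. The points of $Q$ whose addresses, after the prefix $w$, lie in $I_1\times I_2\times\cdots$ form a segment of length $k^{-n}$. Its $\theta$-diameter is at least $c\,\theta(Q)$. It is covered by the cells $K_{wv}$ with $v\in\Sigma$ and $v_j\in I_j$ for all $j\leq|v|$. Since it is connected, there are at least $c/\eps$ such cells. Taking expectations gives
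\begin{equation}\label{eqn54}
\sum_{v\in\Sigma}\ell^{-|v|}\geq c/\eps.
\end{equation}

Second, we use harmonicity. Let $b$ be a value of $h$ on $F_Q$. Each $K_{wv}$ with $v\in\Sigma$ meets $F_Q$. So by \eqref{eqn52}, we have $|h-b|\leq t$ on all these cells, with $t=C\eps\,\theta(Q)$. Let $T$ be a smooth nondecreasing function with $T'=1$ on $[-t,t]$ and $|T|\leq2t$. Let $\psi$ be a cutoff function for $B(x,2\diam Q)$, where $x\in Q$. From $\mcE(h,\psi\,T(h-b))=0$, together with \eqref{eqn32} and \eqref{eqn51}, we get
\begin{align*}
\Gamma(h)\big(Q\cap\{|h-b|\leq t\}\big)&\leq\int\psi\,T'(h-b)\,d\Gamma(h)=-\int T(h-b)\,d\Gamma(h,\psi)\\
&\leq2t\,\mcE(\psi)^{1/2}\,\Gamma(h)\big(B(x,4\diam Q)\big)^{1/2}\leq C\eps\rho^n\theta(Q)^2.
\end{align*}
The cubes $\square_{wv}$, $v\in\Sigma$, have disjoint interiors, so a point lies in at most $2^d$ of them. By \eqref{eqn52} and \eqref{eqn53}, $\Gamma(h)(K_{wv})\geq c\rho^{n+|v|}\eps^2\theta(Q)^2$. Hence
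\begin{equation}\label{eqn55}
\sum_{v\in\Sigma}\rho^{|v|}\leq C/\eps.
\end{equation}

By Lemma \ref{lemma53}, $\rho^{|v|}\geq(\ell\rho)^m\ell^{-|v|}$ for $v\in\Sigma$. So \eqref{eqn54} and \eqref{eqn55} give $(\ell\rho)^m\leq C$. Thus $m$ is bounded, and \eqref{eqn53} gives $\eps\geq c$.
\end{proof}

\section{Non-attainment: touching a face}\label{sec6}
In this section, we combine Theorems \ref{thm41} and \ref{thm52}.\vspace{0.2cm}

\noindent\textbf{Basic setting in Section \ref{sec6}.} We assume that $(h,\theta)$ is a Gaussian pair. By Theorem \ref{thm52} (a), Theorems \ref{thm1} and \ref{thm2} follow once we reach a contradiction. Gaussian pairs are preserved by $\msG$, and by the replacement of $h$ with $-h$.

\begin{definition}\label{def61}
A point $q\in K^\circ$ is a \emph{touching point} if, possibly after applying an element of $\msG$ and changing the sign of $h$, there are $n\geq1$ and $o\in\mathbb{R}^d$ with $o_d=q_d$ such that:

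(i). the cubes of all $n$-cells containing $q$ are cubes of the grid $o+k^{-n}\mathbb{Z}^d$;

(ii). at least one of these cells lies in $\{x_d\leq q_d\}$;

(iii). $h\leq h(q)$ on $K\cap\{x_d\leq q_d\}$ near $q$.
\end{definition}

\begin{proposition}\label{prop62}
There is no touching point.
\end{proposition}
\begin{proof}
Let $q$ be a touching point. We may assume $h(q)=0$. Let $\mathcal Q$ be the set of $n$-cells containing $q$, and let $\mathcal Q^-\neq\emptyset$ consist of those in $\{x_d\leq q_d\}$. Put $p(x)=\pi(k^n(x-o))$ and $y=p(q)\in F$. The map $p$ sends each $Q\in\mathcal Q$ bijectively onto $K$. Let $\iota_Q:K\to Q$ be its inverse, so that $\iota_Q(y)=q$. Near $y$, define
\[
f=-\sum_{Q\in\mathcal Q}h\circ\iota_Q,\qquad u=-\sum_{Q\in\mathcal Q^-}h\circ\iota_Q.
\]

Let $\psi\in\mcF\cap C(K)$ be supported in a small ball around $y$. Let $\tilde\psi$ equal $\psi\circ p$ on the cells in $\mathcal Q$, and $0$ elsewhere. It is continuous and supported near $q$. By (E1), $\tilde\psi\in\mcF$ and
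\[
0=\mcE(h,\tilde\psi)=-\rho^n\mcE(f,\psi).
\]
So $f$ is harmonic in a neighborhood of $y$ in $K$. If $\psi$ is supported off $F$, the same argument works with $\mathcal Q^-$ in place of $\mathcal Q$. So $u$ is harmonic off $F$ near $y$.

By (iii), each term $-h\circ\iota_Q$ of $u$ is nonnegative near $y$. By \eqref{eqn52}, $u$ does not vanish on any open set. Theorem \ref{thm41} (a) and \eqref{eqn52} therefore give, for small $r$,
\[
\Phi(r)\leq C\sup_{B(y,r)}u\leq C\,\theta\big(B(q,k^{-n}r)\big).
\]
Again by (iii), each term $-h\circ\iota_Q$ of $f$ is nonnegative on $F$ near $y$, and $f(y)=0$. Fix $Q\in\mathcal Q$. By Theorem \ref{thm41} (b) and \eqref{eqn38},
\[
\sup_{F\cap B(y,r)}|h\circ\iota_Q|\leq\sup_{B(y,r)}|f|=o\big(\Phi(Ar)\big)=o\Big(\theta\big(B(q,k^{-n}r)\big)\Big).
\]
Take an $m$-cell $K_v$ containing $y$, and $r=2\sqrt d\,k^{-m}$. For large $m$, $Q'=\iota_Q(K_v)$ is an inner cell. The oscillation of $h$ on its face $\iota_Q(K_v\cap F)$ is $o(\theta(Q'))$ as $m\to\infty$. This contradicts Theorem \ref{thm52} (b).
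\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
In a sponge, there are boxes whose faces meet each other only inside holes. The maximum of $h$ on such a box is attained at a touching point.

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $z=(\frac1k,\dots,\frac1k)$ and $b=\frac1k+\frac1{k^2}$, and put
\[
P=\{x\in K:\ \max_j|x_j-z_j|\leq bk^{-2}\}\subset K^\circ.
\]
By the maximum principle, $h$ attains its maximum over $P$ at a point $q$ with $\max_j|q_j-z_j|=bk^{-2}$. After applying an element of $\msG$ to $h$, $P$, $z$ and $q$, we may assume $q_d=z_d+bk^{-2}$.

A $2$-cell containing $q$ has $z$ as a vertex, and the map $x\mapsto(k^2|x_j-z_j|)_{j}$ identifies it with $K$. Let $\xi\in K$ be the image of $q$. Since $\xi_d=b\in(\frac1k,\frac2k)$, a $1$-cell containing $\xi$ has last digit $1$. Its other digits are therefore $0$ or $k-1$. As $\xi_j\leq b<1-\frac1k$, we conclude that $\xi_j\leq\frac1k<b$ for all $j<d$. Thus $P$ coincides with $K\cap\{x_d\leq q_d\}$ near $q$, and (iii) of Definition \ref{def61} holds.

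Condition (i) holds with $n=4$. For (ii), let $K_{ii'}$ be a $2$-cell containing $\xi$. The last digit of $i'$ is $0$ or $1$. If it is $1$, the other digits of $i'$ are $0$ or $k-1$. Replacing the last digit by $0$ then gives another cell, which is the mirror image of $K_{ii'}$ in $\{x_d=b\}$ and hence contains $\xi$. In either case, a $2$-cell in $\{x_d\leq b\}$ contains $\xi$, which gives (ii).

So $q$ is a touching point, contradicting Proposition \ref{prop62}.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
Now let $K$ be a $\USC$. Neighboring cells need not lie on a common grid, so a different argument is required. We look for a touching point along the side of a hole, and must exclude saddles.

Let $\Omega\subset K^\circ$ be open. Call $q\in\Omega$ a \emph{saddle} of $h$ if every neighborhood of $q$ meets at least two components of $\Omega\cap\{h>h(q)\}$.

\begin{lemma}\label{lemma63}
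Each $z\in\Omega$ has a neighborhood $V$ such that $h$ takes only finitely many values at the saddles in $V$.
\end{lemma}
\begin{proof}
By the resistance estimate \cite[Lemma 5.1 and Theorem 5.2]{CQ2}, $|f(x)-f(y)|^2\leq C|x-y|^\zeta\mcE(f)$ for $f\in\mcF$, where $\zeta>0$. Let $u\geq0$ be continuous and subharmonic in $B(y,2r)$, with $u(y)=0$. Apply this estimate to $\psi u$, where $\psi$ is a cutoff function for $B(y,r)$. By \eqref{eqn32} and \eqref{eqn36}, we get
\begin{equation}\label{eqn61}
u(x)\leq C\big(|x-y|/r\big)^{\zeta/2}\sup_{B(y,2r)}u\quad\hbox{ for }x\in B(y,r).
\end{equation}

Fix a compact neighborhood $E\subset\Omega$ of $z$. Let $D$ be a component of $\Omega\cap\{h>t\}$, and let $u=(h-t)1_D$, which is subharmonic in $\Omega$. We claim that, for $x\in D\cap E$ with $u(x)$ small, there is $x'\in D$ with
\begin{equation}\label{eqn62}
u(x')\geq2u(x),\qquad\theta(x,x')\leq Cu(x).
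\end{equation}
Here neither $C$ nor the required smallness depends on $t$ or $D$.

By \eqref{eqn38} and \eqref{eqn52}, we can choose a small $r$ with $\osc_{B(x,r)}h>2u(x)$ and $\theta(B(x,r))\leq Cu(x)$. If $B(x,r)\subset D$, then $u>2u(x)$ somewhere in this ball. Otherwise $u$ vanishes at some $y\in B(x,r)$, and \eqref{eqn61} gives $x'\in B(y,Cr)$ with $u(x')\geq2u(x)$. In both cases \eqref{eqn62} follows.

Choose $\tau>0$ small, and then a small open neighborhood $V$ of $z$ on which $|h-h(z)|<\tau/2$. Suppose that $t\in h(V)$ and that $D$ meets $V$. Starting in $D\cap V$, iterate \eqref{eqn62} until $u\geq2\tau$. The total $\theta$-displacement is at most $4C\tau$, so all the points stay in $E$ if $\tau$ and $V$ are small enough. Hence $D$ meets the compact set
\[
Y=E\cap\{h\geq h(z)+\tau\}.
\]

For $t\leq h(z)+\tau/2$, let $\mathcal N(t)$ be the number of components of $\Omega\cap\{h>t\}$ that meet $Y$. These components are open and cover $Y$, so $\mathcal N(t)$ is finite. It is also nondecreasing in $t$. Let $q\in V$ be a saddle, and let $t'<t=h(q)$. A connected neighborhood of $q$ in $V\cap\{h>t'\}$ meets two components of $\Omega\cap\{h>t\}$. Both meet $Y$, and they lie in the same component of $\Omega\cap\{h>t'\}$. So $\mathcal N(t')<\mathcal N(t)$. This is possible for only finitely many $t$.
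\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Since $N<k^2$, some segment in a side of a $1$-cell lies in $K^\circ$ and meets no other $1$-cell. Take a small cell $K_w$ along it. After a rotation, $K_w$ is an inner cell whose open bottom side $I$ meets no other cell of the same level. Let $R$ be the union of $I$ and the interior of $\square_w$. Then $R$ is convex, and $\Omega=K\cap R$ is open in $K$.

Apply Lemma \ref{lemma63} to $h$ and to $-h$ at a point of $I$. We obtain an open set $V\subset\Omega$ meeting $I$, and a finite set $\Lambda$, such that $h(q)\in\Lambda$ whenever $q\in V$ is a saddle of $h$ or of $-h$.

Let $J\subset V$ be the common vertical side of two adjacent $n$-cells along $I$, and let $p$ be its upper endpoint. The points of $J\setminus\{p\}$ lie in no other $n$-cell. We claim that
\begin{equation}\label{eqn63}
h(J)\cap\Lambda\neq\emptyset.
\end{equation}
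By Theorem \ref{thm52} (b), $h$ is not constant on $J$. After changing the sign of $h$ if necessary, we have $t:=\max_Jh>h(p)$. Choose $q\in J$ with $h(q)=t$. It suffices to show that $q$ is a saddle.

Let $\Delta$ be a small disc centered at $q$ such that $K\cap\Delta\subset\Omega$ and $h>h(p)$ on $K\cap\Delta$. In particular, $p\notin\Delta$. Conditions (i) and (ii) of Definition \ref{def61} hold at $q$ for both sides of $J$. So by Proposition \ref{prop62}, there are points $x^-$ and $x^+$ arbitrarily close to $q$, strictly to the left and to the right of $J$, with $h(x^\pm)>t$. By Lemma \ref{lemma22}, we may join them by a path $\sigma$ in $K\cap\Delta$.

Suppose that $x^-$ and $x^+$ are also joined by a path $\sigma'$ in $\Omega\cap\{h>t\}$. The downward vertical ray from $p$ meets $\Omega$ only in $J$, so $\sigma'$ avoids it. The path $\sigma$ avoids the upward vertical ray from $p$. Hence the loop formed by $\sigma$ and $\sigma'$ has winding number $\pm1$ around $p$. So $p$ lies in a bounded component $O$ of the complement of the loop in $\mathbb{R}^2$. Since $R$ is convex, $K\cap O$ is relatively compact in $\Omega$. Its boundary in $K$ lies on the loop, where $h>h(p)$. This violates the maximum principle. Thus $x^-$ and $x^+$ lie in different components of $\Omega\cap\{h>t\}$. So $q$ is a saddle, and \eqref{eqn63} holds.

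Finally, let $x\in I\cap V$ be a vertex of a subcell of $K_w$. For every large $n$, it is the lower endpoint of a side $J$ as above, of length $k^{-n}$. By \eqref{eqn63} and continuity, $h(x)\in\Lambda$. Such points are dense in $I\cap V$, so $h$ is constant on a segment in $I$. This segment contains a face of an inner cell, which contradicts Theorem \ref{thm52} (b).
\end{proof}

\end{document}
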